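# Fixed-energy inverse scattering with exponential decay: the plane, lattices, and graphene

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a real, bounded, exponentially decaying potential on $\mathbb R^2$, of any size, is determined by its scattering amplitude at one positive energy. On the hexagonal, triangular and $\mathbb Z^d$ lattices we prove the corresponding result for potentials and hopping amplitudes together, up to the natural gauge. For the associated quantum graphs we remove both compact support and symmetry of the edge potentials. Uniqueness can then fail. We describe all potentials with a given scattering matrix and give a necessary and sufficient condition for uniqueness. The main tool is a contour identity for fundamental solutions that is insensitive to Faddeev's exceptional points.

## 1. Results

### 1.1 The plane and lattices

We consider $H=H_0+V$ on $L^2(X)$ in two settings.

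**The plane.** Here $X=\mathbb R^2$, $H_0=-\Delta$, and $V$ is a real function with $|V(x)|\le Ce^{-c|x|}$ for some $c>0$. Every $\lambda>0$ is called *regular*.

**Lattices.** Here $X\subset\mathbb R^d$ is the vertex set of $\mathbb Z^d$ ($d\ge2$), of the triangular lattice, or of the hexagonal lattice. The operator $H_0$ is the adjacency operator, and
$$(Hu)(x)=\sum_{y\sim x}J(x,y)u(y)+b(x)u(x).$$
The coefficients are real, $J(x,y)=J(y,x)\neq0$, and $J-1$ and $b$ decay exponentially. The *regular* energies are the non-threshold points of the spectrum of $H_0$:

- $(-2d,2d)\setminus(2d-4\mathbb Z)$ for $\mathbb Z^d$;
- $(-3,6)\setminus\{-2\}$ for the triangular lattice;
- $(-3,3)\setminus\{0,\pm1\}$ for the hexagonal lattice.

Fix a regular $\lambda$. Put $P_0=H_0-\lambda$, $P=H-\lambda$ and $R_0=(H_0-\lambda-i0)^{-1}$. The pairing $\langle u,v\rangle=\int_Xuv$ is bilinear. A *plane wave* of momentum $k\in\mathbb C^d$ is a solution of $P_0e=0$ equal to $e^{-ik\cdot x}$ times a periodic function (a constant in the plane). For plane waves $e,e'$ of real momenta, the *scattering amplitude* is
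$$A(e',e)=\langle e',V\psi_e\rangle,\qquad \psi_e=(1+R_0V)^{-1}e.$$
The inverse exists by Lemma 8. Up to normalization, $A$ is the kernel of $S(\lambda)-1$, where $S(\lambda)$ is the scattering matrix.

**Theorem 1.** *Two real, bounded, exponentially decaying potentials on $\mathbb R^2$ with the same scattering amplitude at one energy $\lambda>0$ are equal almost everywhere.*

**Theorem 2.** *Two operators $H_1,H_2$ on one of the above lattices have the same scattering amplitude at a regular energy $\lambda$ if and only if*
$$H_1-\lambda=g\,(H_2-\lambda)\,g$$
*for a real function $g$ on $X$ such that $g-1$ decays exponentially. In particular, if $J_1=J_2$, equal amplitudes imply $b_1=b_2$.*

### 1.2 Quantum graphs

Identify each edge of one of these lattices with $[0,1]$. On the edge from $x$ to $y$ consider $-d^2/dz^2+q_{xy}$, where $q_{xy}\in L^2(0,1)$ is real and $q_{yx}(z)=q_{xy}(1-z)$. At a vertex $x$, functions are continuous and their outgoing derivatives sum to $\alpha_xu(x)$, with $\alpha_x\in\mathbb R$. The Kirchhoff condition is $\alpha_x=0$.

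Fix a periodic background $(q_0,\alpha_0)$ with $q_0(z)=q_0(1-z)$, and assume only that
$$\|q_{xy}-q_0\|_{L^2}+|\alpha_x-\alpha_0|\le Ce^{-c|x|}\quad\text{for some }c>0.\tag{1}$$
If $\mu$ is a Dirichlet eigenvalue of $q_{xy}$ with real normalized eigenfunction $\varphi$, put $\rho_{xy}(\mu)=\varphi'(0)^2$. Otherwise put $\rho_{xy}(\mu)=0$. An energy is *admissible* if it is a non-threshold point of a band of the background and is not a Dirichlet eigenvalue of any edge (see §8).

**Theorem 3.** *For $(q,\alpha)$ and $(\tilde q,\tilde\alpha)$ satisfying (1), the following are equivalent.*

*(a) The scattering matrices agree on some open interval of energies admissible for both.*

*(b) They agree at all such energies.*

*(c) We have $\alpha=\tilde\alpha$, each $q_{xy}$ has the same Dirichlet spectrum as $\tilde q_{xy}$, and*
$$\sum_{y\sim x}\rho_{xy}(\mu)=\sum_{y\sim x}\tilde\rho_{xy}(\mu)\quad\text{for all }x,\mu.$$

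*Moreover, $(q,\alpha)$ is determined by its scattering matrix among all pairs satisfying (1) if and only if*
$$\prod_{l=0}^{n-1}\rho_{x_lx_{l+1}}(\mu)=\prod_{l=0}^{n-1}\rho_{x_{l+1}x_l}(\mu)\tag{2}$$
*for every $\mu$ and every cycle $x_0,x_1,\dots,x_n=x_0$.*

Condition (2) has the form of Kolmogorov's reversibility criterion. It holds if all edge potentials are symmetric, so these are determined even among non-symmetric competitors. It also holds if no cycle has a Dirichlet eigenvalue common to all its edges.

For an example of non-uniqueness, put one non-symmetric potential on all six edges of a hexagon. By (c), the clockwise and counterclockwise arrangements have the same scattering matrix.

### 1.3 Previous results

In $\mathbb R^d$ with $d\ge3$, fixed-energy uniqueness for exponentially decaying potentials is due to Novikov [16]; see also [9, 18]. In the plane, the best results I know are the following.

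- Novikov [15] proved uniqueness for exponentially decaying potentials of small norm.
- Bukhgeim's theorem [7] gives uniqueness for compactly supported potentials. See [8] for rough potentials on bounded domains.
- Guillarmou, Salo and Tzou [11] treated $C^{1,\alpha}$ potentials decaying faster than every Gaussian.
- Grinevich and Novikov [10] proved that an exponentially decaying potential with zero amplitude vanishes. They also constructed nonzero real Schwartz potentials with zero amplitude at one energy.

Theorem 1 removes the smallness condition of [15]. By [10], exponential decay cannot be replaced by Schwartz decay.

On lattices, uniqueness was known for finitely supported perturbations, from all energies [1, 6, 12] or from one energy [4, 13]. For exponentially decaying potentials, a Rellich theorem and the absence of embedded eigenvalues were proved in [5].

For quantum graphs, Ando, Isozaki, Korotyaev and Morioka [3] treated the hexagonal lattice with symmetric edge potentials, only finitely many of them perturbed. The later papers [2, 19] cover the square lattice and vertex couplings, and keep both restrictions.

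Our theorems concern uniqueness. We give no reconstruction algorithm or stability estimate.

### 1.4 Method

Let $W=V_1-V_2$. Equal amplitudes give $\langle u_1,Wu_2\rangle=0$ for scattering solutions. We extend this in small steps to solutions of size about $e^{\eta\cdot x}$ and $e^{-\eta\cdot x}$, for every $\eta$ in a plane. This step builds on density arguments as in [18] and on the Fourier division proof of Rellich's theorem, as in [5].

The new step is to choose *arbitrary* fundamental solutions $u_\eta$ of $P_1$ and $v_\eta$ of $P_2$ with these growth rates. Their increments are solutions. Hence the one-form $\langle du_\eta,Wv_\eta\rangle$ is closed, and its integral over a large contour vanishes. We prove a discrete version of this statement. Faddeev's integral equation has to be solved only on the large contour, where it has no exceptional points.

## 2. Preliminaries

### 2.1 Weighted spaces

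Put $\Pi=\mathbb R^2\times\{0\}\subset\mathbb R^d$ and
$$L(\eta,a)=\{u:\ e^{-\eta\cdot x-a|x|}u\in L^2(X)\}.$$
The dual of $L(\eta,a)$ is $L(-\eta,-a)$, and $L(\eta,a)\subset L(\eta',a+|\eta-\eta'|)$. Fix $\varepsilon>0$ such that all perturbations considered have coefficients $O(e^{-4\varepsilon|x|})$. Then $V$ maps $L(\eta,a)$ boundedly into $L(\eta,a-4\varepsilon)$.

We use Green's formula
$$\langle Pw,u\rangle=\langle w,Pu\rangle\tag{3}$$
when $w,Pw\in L(-\eta,-a)$, $u\in L(\eta,a)$, and $Pu$ is in $L(\eta,a)$ or is a Dirac mass $\delta_y$. In the plane, $w$ then lies in the corresponding weighted $H^2$ space, and (3) follows by density of test functions.

Let $P_0(k)$ be the symbol of $P_0$. It is a $2\times2$ matrix for the hexagonal lattice and a scalar otherwise. Put $p(k)=\det P_0(k)$.

For each $\eta$ there is a right inverse $R_\eta$ of $P_0$ that is compact from $L(\eta,-a)$ to $L(\eta,a')$ for all $a,a'>0$:

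- For $\eta=0$, take the outgoing resolvent $R_0$, which equals its transpose.
- In the plane with $\eta\ne0$, use $1/p(\xi-i\eta)\in L^1+L^2$.
- On a lattice, use a distributional inverse of $p(\xi-i\eta)$ on the torus, multiplied by the adjugate of the symbol. Every nonzero real-analytic function has such an inverse [14], and its Fourier coefficients grow at most polynomially.

In each case the weighted kernel is Hilbert–Schmidt. By (3), the transpose satisfies
$$R_\eta^TP_0w=w\qquad\text{if }w,P_0w\in L(-\eta,-a)\text{ for some }a>0.\tag{4}$$

### 2.2 The Fermi variety

Let $\mathcal C=\{k\in\mathbb C^d:p(k)=0\}$, taken modulo the dual lattice in the discrete case. Put $\mathcal C_\eta=\mathcal C\cap\{\operatorname{Im}k=\eta\}$. The map $\operatorname{Im}:\mathcal C\to\mathbb R^d$ is proper, and $\mathcal C=-\mathcal C$. Call $k\in\mathcal C_\eta$ *accessible* if $\operatorname{dist}(k,\mathcal C_{t\eta})\to0$ as $t\uparrow1$.

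**Lemma 4.** *We have $dp\ne0$ on $\mathcal C$. For $\eta\in\Pi\setminus\{0\}$, every point of $\mathcal C_\eta$ is accessible.*

*Proof.* Accessible points form a closed subset of $\mathcal C_\eta$. A point $k=\theta+i\eta$ of a smooth curve in $\mathbb C^2$ is accessible in either of two cases.

(i) The gradient at $k$ is not a complex multiple of a real vector. Then $\operatorname{Im}$ is a local diffeomorphism on the curve.

(ii) Near $k$ the curve is $\{\theta+i\xi:F(\xi)=0\}$, where $F$ is holomorphic and real for real $\xi$, and
$$\eta\cdot\nabla F(\eta)>0,\qquad F''(\eta)(T,T)<0$$
for a real $T\perp\nabla F(\eta)$. Indeed, the curve is then $\xi=sT+\phi(s)\eta$ with $\phi(0)=1$, $\phi'(0)=0$ and $\phi''(0)>0$. Small imaginary $s$ give $\operatorname{Re}\xi=t\eta$ for every $t<1$ close to $1$.

*The plane.* Here $p=k\cdot k-\lambda$, and (i) holds at every nonreal point.

*The lattice $\mathbb Z^d$.* Here $p=2\sum\cos k_j-\lambda$. A singular point has all $\sin k_j=0$, which is excluded for regular $\lambda$.

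Freeze the real coordinates $k_3,\dots,k_d$. This leaves the curve $\cos k_1+\cos k_2=E$, with $E$ real. If $E=0$, then $k_2=\pi\pm k_1$ and accessibility is clear. Otherwise we may assume $E>0$, after shifting all $k_j$ by $\pi$ and changing the sign of $\lambda$.

If (i) fails, then $\beta_1\sin k_1=\beta_2\sin k_2$ for a real pair $(\beta_1,\beta_2)\neq0$. So $\cos k_1$ is a root of the nonzero real polynomial
$$f(z)=\beta_1^2(1-z^2)-\beta_2^2\big(1-(E-z)^2\big).$$
Since $f(1)f(E-1)\le0$, its roots are real. Thus both cosines are real. As $\eta\ne0$, one sine is nonzero and imaginary, so the other is imaginary or zero. Hence $\operatorname{Re}k_1,\operatorname{Re}k_2\in\pi\mathbb Z$. Put $c_j=\cosh\eta_j$. Up to exchanging indices, $E=c_1-c_2$ or $E=c_1+c_2$.

In the first case (ii) applies to $F=\cosh\xi_1-\cosh\xi_2-E$. Indeed $|\eta_1|>|\eta_2|$, and $T=(\sinh\eta_2,\sinh\eta_1)$ gives
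$$F''(T,T)=-(c_1-c_2)(c_1c_2+1)<0.$$

In the second case $E>2$. Since $\lambda<2d$, we have $d\ge3$ and $\sum_{j\ge3}\cos k_j<d-2$. An arbitrarily small real change of $k_3,\dots,k_d$ therefore lowers $E$. The ellipses $\cos(\mathbb R+i\eta_1)$ and $E-\cos(\mathbb R+i\eta_2)$, one of which may be a segment, touch externally at one point. When $E$ is lowered slightly they intersect near that point. So $k$ is a limit of points of $\mathcal C_\eta$ already shown to be accessible.

*The triangular and hexagonal lattices.* Choose shortest periods with $v_1+v_2+v_3=0$, and put $\beta_j=k\cdot v_j/2$. Up to a constant factor,
$$p=\cos\beta_1\cos\beta_2\cos\beta_3-\kappa,$$
where $8\kappa=\lambda+2$ or $8\kappa=\lambda^2-1$, respectively. Thus $\kappa\in(-\frac18,1)\setminus\{0\}$.

Put $x_j=\tan\beta_j$, and let $\Sigma_1,\Sigma_2,\Sigma_3$ be the elementary symmetric polynomials. On $\mathcal C$ we have $\prod(1+ix_j)=1/\kappa$, that is,
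$$\Sigma_3(x)=\Sigma_1(x),\qquad \Sigma_2(x)=m:=1-1/\kappa\in(-\infty,0)\cup(9,\infty);\tag{5}$$
here we also used $\prod(1-ix_j)=1/\kappa$. Moreover $dp=-\kappa\sum x_j\,d\beta_j$. This vanishes only if $x_1=x_2=x_3$, which would force $m\in\{0,9\}$.

Suppose (i) fails. Then the $x_j$ are collinear in $\mathbb C$. Write $x_j=c+\omega t_j$ with $\omega\neq0$, $t\in\mathbb R^3\setminus\{0\}$ and $\sum t_j=0$. Put $\tau_j=\Sigma_j(t)$. Then $\tau_2<0$ and $\vartheta:=-27\tau_3^2/(4\tau_2^3)\in[0,1]$. By (5),
$$\omega^2\tau_2=m-3c^2,\qquad \omega^3\tau_3=c(2c^2+3-m).\tag{6}$$
We claim that $c$ and $\omega$ are both real or both imaginary.

If $\tau_3=0$, then either $c=0$ and $\omega^2$ is real, or $c^2=(m-3)/2$ and $\omega^2=(9-m)/(2\tau_2)$ have the same sign.

If $\tau_3\ne0$, then $c^2$ is a root of
$$z(2z+3-m)^2-4\vartheta(z-m/3)^3.$$
This polynomial is positive at the smaller of $0$ and $(m-3)/2$, and negative at the larger. Its cubic coefficient is nonnegative. So all its roots are real. Now (6) shows that $\omega^2$ and $c/\omega$ are real, proving the claim.

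If the $x_j$ are real, then $\eta=0$. Hence $x_j=iy_j$ with $y_j$ real. It follows that $\operatorname{Re}\beta_j\in\frac\pi2\mathbb Z$, and $y_j$ is $\tanh a_j$ or $\coth a_j$, where $a_j=\operatorname{Im}\beta_j$. Take $F=\log(\kappa^{-1}\prod\cos\beta_j)$ as a function of the $a_j$. Then $\eta\cdot\nabla F=\sum a_jy_j>0$. For the tangent vector $T_j=y_{j+1}-y_{j+2}$, (5) gives
$$F''(T,T)=\sum_j(1-y_j^2)T_j^2=\big(2\Sigma_1^2-6\Sigma_2-2\Sigma_2^2+6\Sigma_1\Sigma_3\big)(y)=-4\Sigma_1(y)^2-2m(m-3)<0.$$
So (ii) applies. ∎

Let $\eta,\eta'\in\Pi$, $0<\gamma<\varepsilon/2$ and $|\eta-\eta'|<\gamma/2$. Call $(\eta,\eta',\gamma)$ *linked* if every connected component of $\mathcal C\cap\{|\operatorname{Im}k-\eta|<\varepsilon\}$ that meets $\{|\operatorname{Im}k-\eta|<2\gamma\}$ also meets $\mathcal C_{\eta'}$. Then $(-\eta,-\eta',\gamma)$ is linked too.

Only finitely many components meet the compact set $\mathcal C_\eta$. By properness, for small $\gamma$ they contain all points of $\mathcal C$ with $|\operatorname{Im}k-\eta|<2\gamma$. Lemma 4 therefore gives:

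**(L)** *For each $\eta\in\Pi$ there is $\gamma$ such that $(\eta,t\eta,\gamma)$ is linked for all $t\le1$ close to $1$.*

**Lemma 5 (division).** *Let $(\eta,\eta',\gamma)$ be linked. Suppose $f\in L(-\eta,-\varepsilon)$ annihilates all plane waves with $\operatorname{Im}k$ in a neighborhood of $\eta'$. Then $w=R_{\eta'}^Tf$ lies in $L(-\eta,-\gamma)$, and $P_0w=f$. If $\eta'=0$, it suffices that $f$ annihilate the plane waves of real momentum.*

*Proof.* The Fourier transform $\hat f$ is holomorphic for $|\operatorname{Im}k-\eta|<\varepsilon$. For $k\in\mathcal C$, the rows of $\operatorname{adj}P_0(k)$ are left null vectors of $P_0(k)$ and so define plane waves. Hence $\operatorname{adj}P_0(k)\hat f(k)$ vanishes on $\mathcal C$ near $\mathcal C_{\eta'}$. For $\eta'=0$ this follows from vanishing on $\mathcal C_0$, since $p$ is real for real $k$ and $dp\ne0$.

By the identity theorem, the same function vanishes on $\mathcal C\cap\{|\operatorname{Im}k-\eta|<2\gamma\}$. Since $dp\neq0$, the function $P_0(k)^{-1}\hat f(k)$ is holomorphic in this tube. In the plane, $|p|\ge1$ outside a bounded part of the tube. The Paley–Wiener theorem gives $w\in L(-\eta,-\gamma)$ with $P_0w=f$. Finally, $w=R_{\eta'}^Tf$ by (4). ∎

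## 3. Fundamental solutions for large weights

### 3.1 The plane

Scale so that $\lambda=1$, and identify $\mathbb R^2$ with $\mathbb C$. For $\zeta=re^{i\varphi}$ with $r$ large, put
$$e_\zeta(z)=\exp\tfrac12(\zeta z-\bar z/\zeta).$$
Then $P_0e_\zeta=0$ and $|e_\zeta(z)|=e^{\eta(\zeta)\cdot z}$, where $\eta(-\zeta)=-\eta(\zeta)$. As $\varphi$ varies, $\eta(\zeta)$ traverses the circle of radius $(r-r^{-1})/2$.

We use Faddeev's Green function in the form
$$\Phi_\zeta(z)=\frac1{2\pi}\operatorname{Re}\int_\zeta^\infty e_w(z)\,\frac{dw}w.$$
The path avoids $0$ and tends to infinity in a direction where $\operatorname{Re}(wz)<0$. The residue at $0$ is the Bessel function $J_0(|z|)$, which is real, so the choice of path does not matter.

The function $\Phi_\zeta$ solves $P_0\Phi_\zeta=0$ for $z\ne0$. Integrating along $|w|=r$ and then along the ray $wz<0$ gives $\Phi_\zeta=-\frac1{2\pi}\log|z|+O(1)$ as $z\to0$. Hence $P_0\Phi_\zeta=\delta_0$. Moreover,
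$$\partial_\varphi\Phi_\zeta=\frac1{2\pi}\operatorname{Im}e_\zeta,\qquad |\Phi_\zeta(z)|\le\frac{C|e_\zeta(z)|}{r|z|},\tag{7}$$
$$\Phi_\zeta(z)=-\frac1\pi\operatorname{Re}\frac{e_\zeta(z)}{\zeta z}+|e_\zeta(z)|\,O\Big(\frac1{r^2|z|^2}+\frac1{r^3|z|}\Big).\tag{8}$$

The derivative formula is immediate. For the estimates, rotate so that $z>0$ and substitute $s=(w-w^{-1})/2$. The integral becomes $\int_{s_0}^\infty e^{zs}(s^2+1)^{-1/2}ds$. Integrate along $s_0+e^{\pm3\pi i/4}\mathbb R_+$, with the sign of $\operatorname{Im}s_0$ (either sign if $s_0$ is real). On this ray $|s|\ge|s_0|/\sqrt2$. This gives (7), and one integration by parts gives (8).

Now solve
$$u=\Phi_\zeta(\cdot-x)-\Phi_\zeta*(Vu).\tag{9}$$
By (7) and the inequality
$$\frac{|z-x|}{|z-w||w-x|}\le\frac1{|z-w|}+\frac1{|w-x|},$$
the map $u\mapsto\Phi_\zeta*(Vu)$ has norm $O(1/r)$ for the norm $\sup_z|z-x||u(z)|/|e_\zeta(z-x)|$. For large $r$ we obtain a solution $u_\zeta^x$ of $Pu=\delta_x$ with
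$$|u^x_\zeta(z)|+r\,|u^x_\zeta(z)-\Phi_\zeta(z-x)|\le\frac{C|e_\zeta(z-x)|}{r|z-x|}.\tag{10}$$
The convolution in (9) is locally bounded, so the singularity at $x$ is logarithmic. Thus $u_\zeta^x\in L(\eta(\zeta),a)$ for every $a>0$.

### 3.2 Lattices

We use height functions and solutions supported in cones, in the spirit of [4, 5, 13]. List the following directions $\nu_j\in\Pi$ in cyclic order:

- for $\mathbb Z^d$, the four directions $(\pm1,\pm1,0,\dots,0)$;
- for the triangular lattice, the six directions perpendicular to edges;
- for the hexagonal lattice, the six directions parallel to edges.

Let $h_j:X\to\mathbb Z$ number the values of $\nu_j\cdot x$ consecutively in increasing order. Normalize the common length of the $\nu_j$ so that $h_j(x)=\nu_j\cdot x+O(1)$. Inspection of the edges at a vertex shows the following.

- Along an edge, $h_j$ changes by at most $1$.
- Each $x$ has exactly one neighbor $\sigma_jx$ at which both $h_j$ and $h_{j+1}$ are larger. The map $\sigma_j$ is a bijection, and $\sigma_jx-x\in\Pi$.
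- The neighbors at which $h_j$ is larger are $\sigma_{j-1}x$ and $\sigma_jx$. These may coincide in the hexagonal lattice.

Write $P=S+Q$ with $(Su)(x)=J(x,\sigma_jx)u(\sigma_jx)$, and define the kernel
$$G_j=\sum_{n\ge0}(-S^{-1}Q)^nS^{-1}.$$
A nonzero entry of $S^{-1}Q$ is a step $y\to\sigma_jx$ of weight $P(x,y)/J(x,\sigma_jx)$, where $y\ne\sigma_jx$. Such a step lowers neither $h_j$ nor $h_{j+1}$, and raises at least one of them. So $G_j(x,y)$ is a finite sum over self-avoiding paths from $\sigma_jy$ to $x$. We have $PG_j=G_jP=1$, and
$$G_j(x,y)=0\quad\text{unless }h_j(x)>h_j(y)\text{ and }h_{j+1}(x)>h_{j+1}(y).\tag{11}$$

From each vertex there is at most one step preserving $h_j$, and at most one preserving $h_{j+1}$. The weights of these steps are ratios of values of $J$. Since $J-1$ is summable, their product along any self-avoiding path is uniformly bounded. The remaining steps have bounded weights and a bounded number of choices. Hence, for $s,s'>0$,
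$$\sum_x|G_j(x,y)|\,e^{-s(h_j(x)-h_j(y))-s'(h_{j+1}(x)-h_{j+1}(y))}\le C\sum_{n\ge0}\big(e^{-s}+e^{-s'}+Ce^{-s-s'}\big)^n.$$
Given $s_*>0$, it follows that
$$|G_j(x,y)|\le C_\eta e^{\eta\cdot(x-y)},\qquad\eta=s\nu_j+s'\nu_{j+1},\tag{12}$$
whenever $s,s'\ge s_*$ and $s+s'$ is large enough. The path description also gives:

**(B)** *On pairs with $h_j(x)=h_j(y)+1$, the kernels $G_j$ and $G_{j-1}$ are uniformly bounded, and they vanish unless $x-y\in\Pi$.*

In both settings we have proved the following.

**Lemma 6.** *For all but finitely many unit vectors $\omega\in\Pi$, all sufficiently large $r$, and all $y$, the equation $Pu=\delta_y$ has a solution lying in $L(r\omega,a)$ for every $a>0$.*

## 4. Solvability and approximation for every weight

**Lemma 7.** *If $Pw=0$ and $w\in L(-\eta,-a)$ for some $\eta\in\Pi$ and $a>0$, then $w=0$.*

*Proof.* Let $\Omega$ be the set of $\eta\in\Pi$ for which $w\in L(-\eta,-a)$ with some $a>0$. It is open and nonempty.

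Suppose $t\eta\in\Omega$ for all $t<1$ close to $1$. By (L), choose such an $\eta'=t\eta$ with $(\eta,\eta',\gamma)$ linked. The function $f=P_0w=-Vw$ lies in $L(-\eta,-\varepsilon)$. By (3) it annihilates the plane waves with $\operatorname{Im}k$ near $\eta'$. Lemma 5 and (4) give $\eta\in\Omega$.

Thus $\Omega$ contains the outward ray from each of its nonzero points. Choose such a ray in a direction allowed by Lemma 6. Then $w(y)=\langle w,Pu\rangle=\langle Pw,u\rangle=0$ for every $y$. ∎

**Lemma 8.** *For $\eta\in\Pi$ and $0<a\le\varepsilon$, the operator $P$ has a bounded right inverse $L(\eta,-\varepsilon)\to L(\eta,a)$, and $Pu=\delta_y$ has a solution in $L(\eta,a)$. Also, $1+R_0V$ is invertible on $L(0,\varepsilon)$.*

*Proof.* Let $\mathcal N$ be the span of the plane waves with $|\operatorname{Im}k-\eta|<a$. For $h\in L(\eta,-\varepsilon)$ and $e\in\mathcal N$,
$$P(R_\eta h+e)=(1+VR_\eta)h+Ve.$$
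These functions form a closed subspace of $L(\eta,-\varepsilon)$, because it contains the range of the Fredholm operator $1+VR_\eta$.

Suppose $w\in L(-\eta,\varepsilon)$ annihilates this subspace. Then $w=-R_\eta^TVw$, and $Vw$ annihilates $\mathcal N$. Lemma 5 with $\eta'=\eta$ gives $w\in L(-\eta,-\gamma)$ and $Pw=0$. By Lemma 7, $w=0$.

So the subspace is the whole space, and a finite-dimensional part of $\mathcal N$ suffices. This gives a bounded right inverse. In the plane, subtracting a cutoff of a free fundamental solution reduces $Pu=\delta_y$ to an equation with compactly supported $L^2$ data.

Finally, suppose $u=-R_0Vu$ and put $f=Vu$. Then $\langle R_0f,\bar f\rangle=-\langle u,V\bar u\rangle$ is real. By Stone's formula, its imaginary part is the integral of $|\langle f,e\rangle|^2$ over normalized plane waves of real momentum, against a positive density. So $f$ annihilates these waves. Lemmas 5 and 7 give $u=0$, and the Fredholm alternative applies. ∎

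**Lemma 9 (approximation).** *Let $(\eta,\eta',\gamma)$ be linked and $0<a\le\varepsilon/2$. Every solution of $Pu=0$ in $L(\eta,\gamma)$ is a limit in $L(\eta,\varepsilon)$ of solutions lying in $L(\eta',a)$. If $\eta=\eta'=0$, linear combinations of the scattering solutions $\psi_e$ suffice.*

*Proof.* Let $f\in L(-\eta,-\varepsilon)$ annihilate the approximating solutions. By Hahn–Banach and (3), it suffices to show that $f=Pw$ with $w\in L(-\eta,-\gamma)$.

Let $B$ be the right inverse of Lemma 8 for $(\eta',a)$, and put $w=B^Tf\in L(-\eta',\varepsilon)$. If $u\in L(\eta',a)$ and $Pu\in L(\eta',-\varepsilon)$, then $u-BPu$ is an approximating solution. Hence
$$\langle f,u\rangle=\langle w,Pu\rangle.$$
Taking plane waves for $u$ shows that $f-Vw\in L(-\eta,-\varepsilon)$ annihilates those with $\operatorname{Im}k$ near $\eta'$. Taking $u=R_{\eta'}h$ gives $w=R_{\eta'}^T(f-Vw)$. Lemma 5 now gives $w\in L(-\eta,-\gamma)$ and $Pw=f$.

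For the last statement put $w=(1+R_0V)^{-1}R_0f$. Then $w=R_0(f-Vw)$, and
$$\langle f-Vw,e\rangle=\langle f-Vw,\psi_e+R_0V\psi_e\rangle=\langle f,\psi_e\rangle=0.$$
Apply Lemma 5 again. ∎

## 5. The contour identity

Suppose that $H_1$ and $H_2$ have the same amplitude at $\lambda$. Put $W=V_1-V_2=P_1-P_2$. For $0<\gamma\le\varepsilon$, let $\mathcal O(\eta,\gamma)$ be the statement
$$\langle u,Wv\rangle=0\quad\text{whenever }u\in L(\eta,\gamma),\ v\in L(-\eta,\gamma),\ P_1u=P_2v=0.$$
The form $\langle u,Wv\rangle$ is continuous on $L(\eta,\varepsilon)\times L(-\eta,\varepsilon)$. So Lemma 9 gives:

**(T)** *If $(\eta,\eta',\gamma)$ is linked and $\mathcal O(\eta',a)$ holds for some $a>0$, then $\mathcal O(\eta,\gamma)$ holds.*

**Proposition 10.** *For every $\eta\in\Pi$, the statement $\mathcal O(\eta,\gamma)$ holds for some $\gamma>0$. One can choose $\gamma$ uniformly on compact sets.*

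*Proof.* The equations $e=\psi^j_e+R_0V_j\psi^j_e$ and the symmetry of $R_0$ give
$$\langle\psi^1_{e'},W\psi^2_e\rangle=A_1(e,e')-A_2(e',e).$$
Applied to two equal perturbations, this shows that each amplitude is symmetric. So the right side vanishes, and Lemma 9 proves the assertion at $\eta=0$.

The statement $\mathcal O(\eta,\gamma)$ implies $\mathcal O(\eta',\gamma/2)$ for $|\eta'-\eta|\le\gamma/2$. This gives openness and local uniformity. By (L) and (T), no ray from $0$ has a first point at which the assertion fails. ∎

**Proposition 11.** *Let $\mathcal D\subset\Pi$ be a closed disc centered at $0$, and let $\gamma>0$ be sufficiently small. Let $\eta_0,\dots,\eta_n=\eta_0$ be points of $\mathcal D$ with $|\eta_{l+1}-\eta_l|\le\gamma$. Fix $x,y\in X$, and choose any*
$$u_l\in L(\eta_l,\gamma),\quad v_l\in L(-\eta_l,\gamma),\qquad P_1u_l=\delta_x,\quad P_2v_l=\delta_y,$$
*indexed by $l$ modulo $n$. Then*
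$$\sum_l\langle u_{l+1}-u_l,\,Wv_l\rangle=0.\tag{13}$$

*Proof.* Take $\gamma$ so small that $\mathcal O(\eta,2\gamma)$ holds throughout $\mathcal D$. Let $(\eta'_l,u'_l,v'_l)$ be a second such system, with $|\eta_l'-\eta_l|\le\gamma$. A difference of two fundamental solutions with the same pole solves the homogeneous equation. Using orthogonality, summation by parts, and orthogonality again, we get
$$\begin{aligned}
\sum_l\langle u_{l+1}-u_l,Wv_l\rangle&=\sum_l\langle u_{l+1}-u_l,Wv'_l\rangle=-\sum_l\langle u_{l+1},W(v'_{l+1}-v'_l)\rangle\\
&=-\sum_l\langle u'_{l+1},W(v'_{l+1}-v'_l)\rangle=\sum_l\langle u'_{l+1}-u'_l,Wv'_l\rangle.
\end{aligned}$$
Shrink the chain radially to $0$ in finitely many such steps. Lemma 8 supplies fundamental solutions at each stage. At the last stage choose all the $u_l$ equal. ∎

## 6. Proof of Theorem 1

Fix $y\in\mathbb C$ and $h\in\mathbb C$ with $|h|=1$. For large $r$ put $x=y-2h/r$. Apply (13) with $n$ large and
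$$\zeta_l=re^{2\pi il/n},\qquad\eta_l=\eta(\zeta_l).$$
Take $u_l=u^x_{\zeta_l}$ for the potential $V_1$, and $v_l=u^y_{-\zeta_l}$ for $V_2$. The constants below are independent of $r$ and $n$.

Write $\zeta=\zeta_l$, $\zeta'=\zeta_{l+1}$ and $\Psi=\Phi_{\zeta'}-\Phi_\zeta$. By (7), once $n$ is large in terms of $r$,
$$|\Psi(z)|\le Cn^{-1}|e_\zeta(z)|e^{\varepsilon|z|},\qquad |e_{\zeta'}(z)|\le|e_\zeta(z)|e^{\varepsilon|z|}.$$
By (9), the difference $U=u_{l+1}-u_l$ satisfies
$$U+\Phi_{\zeta'}*(V_1U)=\Psi(\cdot-x)-\Psi*(V_1u_l).$$

Use the norm $\sup_z|f(z)|e^{-\varepsilon|z|}/|e_\zeta(z-x)|$. The function $U$ has finite norm, since it is locally bounded and (10) holds. The operator $f\mapsto\Phi_{\zeta'}*(V_1f)$ has norm $O(1/r)$. The two terms on the right have norms $O(1/n)$ and $O(1/(nr))$. Therefore
$$U=\Psi(\cdot-x)+O\big(1/(nr)\big)$$
in this norm. The product $e_\zeta(z-x)e_{-\zeta}(z-y)=e_\zeta(2h/r)$ is bounded. So (10) gives
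$$\langle U,Wv_l\rangle=\big\langle\Psi(\cdot-x),\,W\Phi_{-\zeta}(\cdot-y)\big\rangle+O\big(1/(nr^2)\big).$$
Sum over $l$ and let $n\to\infty$. With $dz$ denoting area measure, (13) and (7) yield
$$\int_0^{2\pi}\!\!\int_{\mathbb C}W(z)\,\operatorname{Im}e_\zeta(z-x)\;r\,\Phi_{-\zeta}(z-y)\,dz\,d\varphi=O(1/r).\tag{14}$$

Now let $r\to\infty$. By (7), (8) and dominated convergence, we may replace $r\Phi_{-\zeta}(z-y)$ by
$$\frac1\pi\operatorname{Re}\frac{e^{-i\varphi}e_{-\zeta}(z-y)}{z-y}.$$
The integrand in (14) becomes
$$\frac{W(z)}{2\pi}\operatorname{Im}\left[e_\zeta(2h/r)\left(\frac{e^{-i\varphi}}{z-y}+\frac{e^{i\varphi}}{\overline{z-y}}\,e^{\,i\operatorname{Im}((\zeta+1/\bar\zeta)(z-y))}\right)\right].$$
The integral of the second term tends to zero by the Riemann–Lebesgue lemma, since $W(z)/|z-y|$ is integrable. In the first term, $e_\zeta(2h/r)\to\exp(he^{i\varphi})$, and
$$\int_0^{2\pi}\exp(he^{i\varphi})\,e^{-i\varphi}\,d\varphi=2\pi h.$$
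Hence
$$\operatorname{Im}\Big(h\int_{\mathbb C}\frac{W(z)}{z-y}\,dz\Big)=0.$$
Taking $h=1$ and $h=i$ shows that the Cauchy transform of $W$ vanishes at every $y$. Applying $\partial_{\bar y}$ gives $W=0$. ∎

## 7. Proof of Theorem 2

Assume that the amplitudes agree. Let $G_j^1$ and $G^2_j$ be the kernels of §3.2 for $P_1$ and $P_2$.

**Step 1: there is $\gamma_*>0$ such that $\mathcal O(r\nu_j,\gamma_*)$ holds for all $j$ and all large $r$.**

Up to a constant factor and an additive constant, $p(k)$ is the sum of $e^{-ik\cdot v}$ over the shortest periods $v$. Exactly two of these, $v$ and $v'$, maximize $\nu_j\cdot v$. They form a basis of the periods in $\Pi$. Put $k=ir\nu_j+k'$ and use the coordinates
$$z_1=e^{-ik'\cdot(v'-v)},\qquad z_2=e^{-ik'\cdot v},\qquad z_l=e^{-ik'_l}\quad(l\ge3).$$
The equation of $\mathcal C$ becomes $1+z_1+O(e^{-cr})=0$. The error is holomorphic and uniform on compact subsets of $(\mathbb C\setminus\{0\})^d$.

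Fix $\beta$ and $\gamma_*$, independent of $r$, with
$$\{|\operatorname{Im}k'|<2\gamma_*\}\subset \mathcal U:=\{\max_l|\log|z_l||<\beta\}\subset\{|\operatorname{Im}k'|<\varepsilon\}.$$
By Rouché's theorem, for large $r$ the set $\mathcal C\cap\mathcal U$ is a graph $z_1=-1+O(e^{-cr})$ over a product of annuli. It is therefore connected. Its point with $z_2=\dots=z_d=1$ has imaginary part $\eta'\in\Pi$ with $\eta'=r\nu_j+O(e^{-cr})$. So $(r\nu_j,\eta',\gamma_*)$ is linked. Proposition 10 and (T) complete the step.

**Step 2: evaluating the contour identity.**

Apply (13), with the roles of $x$ and $y$ exchanged, to a fine subdivision of the polygon with vertices $r\nu_j$. Take $\gamma\le\gamma_*/4$. At points of the side $[r\nu_j,r\nu_{j+1}]$ at distance at least $\gamma_*/4$ from its ends, choose
$$u_l=G^1_j(\cdot,y),\qquad v_l=G_j^2(x,\cdot).$$
For large $r$ this is allowed by (12). At the remaining points use Lemma 8.

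Only terms near the vertices of the polygon can be nonzero. Near $r\nu_j$, Step 1 lets us replace every $v_l$ by $G_j^2(x,\cdot)$, after which the terms telescope. We obtain the identity of kernels
$$\sum_jG_j^2W(G_j^1-G^1_{j-1})=0.$$
The products converge absolutely by (12). Since $G_j^2WG_j^1=G^2_j-G_j^1$, this says
$$\sum_jK_j=0,\qquad K_j:=G_j^2-G^1_{j-1}-G_j^2WG^1_{j-1}.\tag{15}$$

Direct computation gives $P_2K_j=0$ and $K_jP_1=0$. By (11), both $G^2_j$ and $G^1_{j-1}$ raise $h_j$ by at least $1$, while $W$ lowers it by at most $1$. Hence
$$K_j(x,y)=0\quad\text{if }h_j(x)\le h_j(y).\tag{16}$$

Suppose $h_j(x)=h_j(y)+1$. Then only edges between these two levels contribute to $(G_j^2WG^1_{j-1})(x,y)$. By (B), this term tends to zero as $|h_j(y)|\to\infty$. Also by (B), $K_j(x,y)=0$ for such pairs unless $x-y\in\Pi$.

**Step 3: constructing the gauge.**

By (15) there are kernels $Z_j$, indexed cyclically, with $Z_0=0$ and $Z_{j-1}-Z_j=K_j$. They satisfy $P_2Z_j=Z_jP_1=0$.

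For given $x,y$, the indices $j$ with $h_j(x)\le h_j(y)$ are those with $\nu_j\cdot(x-y)\le0$. They form a nonempty cyclic interval. By (16), the numbers $Z_{j-1}(x,y)$ and $Z_j(x,y)$ for all these $j$ have one common value. Call it $Z(x,y)$.

We claim that $P_2Z$ and $ZP_1$ are diagonal.

If $x-y\notin\Pi^\perp$, choose $j$ with $h_j(x)<h_j(y)$. Then $Z=Z_j$ at $(x,y)$ and at every pair obtained by moving one of the two points to a neighbor. So both products vanish at $(x,y)$.

If $x-y\in\Pi^\perp$, all heights of $x$ and $y$ agree. Choose $j$ with $\sigma_{j-1}x\ne\sigma_jx$. Then $Z(\cdot,y)=Z_j(\cdot,y)$ at $x$ and at all its neighbors except $\sigma_jx$. At that neighbor, $Z=Z_{j-1}=Z_j+K_j$. Thus
$$(P_2Z)(x,y)=J_2(x,\sigma_jx)\,K_j(\sigma_jx,y).$$
In the same way, choose $j$ such that $y'=\sigma_j^{-1}y$ satisfies $\sigma_{j-1}y'\ne y$. Then
$$(ZP_1)(x,y)=K_j(x,y')\,J_1(y',y).$$
By Step 2, both expressions vanish unless $x-y\in\Pi$, that is, unless $x=y$. This proves the claim.

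Write $P_2Z=f$ and $ZP_1=g$, where $f,g$ are functions on $X$. If $\sigma_{j-1}x\ne\sigma_jx$, then
$$G_j^2(\sigma_jx,x)=1/J_2(x,\sigma_jx),\qquad G^1_{j-1}(\sigma_jx,x)=0.$$
The formulas above and Step 2 now show that $f(x)\to1$ and $g(x)\to1$ as $\min_j|h_j(x)|\to\infty$.

We have $fP_1=P_2ZP_1=P_2g$. On an edge $xy$ this reads $f(x)J_1=J_2g(y)$ and $f(y)J_1=J_2g(x)$. Hence $f(x)g(x)=f(y)g(y)$. By connectedness, $fg\equiv1$, and so
$$P_1=gP_2g.$$

In particular $g(x)g(y)=J_1(x,y)/J_2(x,y)$ on edges. Join $x$ to infinity by a self-avoiding path that stays in $\{|z|\ge|x|-C\}$ and along which $\min_j|h_j|\to\infty$. Then $g(x)$ is the alternating product of the ratios $J_1/J_2$ along this path. So $g$ is real and $g-1$ decays exponentially. If $J_1=J_2$, then $g=1$.

**The converse.** Suppose $P_1=gP_2g$, and decrease $\varepsilon$ to suit the decay of $g-1$. Then $\psi=g\psi_e^1$ solves $P_2\psi=0$, and $\psi-\psi_e^1$ decays exponentially. By (4),
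$$\psi=e+R_0P_0\psi=e-R_0V_2\psi,$$
so $\psi=\psi_e^2$. By (3),
$$A_2(e',e)=-\langle e',P_0\psi\rangle=-\langle e',P_0\psi^1_e\rangle=A_1(e',e).\qquad∎$$

## 8. Proof of Theorem 3

### 8.1 Reduction to the vertices

Let $s_{xy}(E)$ and $c_{xy}(E)$ be the values at $z=1$ of the solutions of $-u''+q_{xy}u=Eu$ with initial data $(u,u')=(0,1)$ and $(1,0)$, respectively. We use the following standard facts; see [17] for the inverse spectral statements.

1. These functions are entire in $E$ and locally Lipschitz in the potential, locally uniformly in $E$. The function $s_{xy}=s_{yx}$ is determined by its zeros, which are the Dirichlet eigenvalues.
2. The Weyl function $-c_{xy}/s_{xy}$ maps the upper half-plane into itself. It has residue $-\rho_{xy}(\mu)$ at $\mu$, and equals $-\sqrt{-E}+o(1)$ as $E\to-\infty$.
3. At a Dirichlet eigenvalue, $\rho_{xy}(\mu)\rho_{yx}(\mu)=(\partial_Es_{xy}(\mu))^{-2}$.
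4. The Dirichlet eigenvalues and the numbers $\rho_{xy}(\mu)$ determine $q_{xy}$. Any one of these numbers can be changed to any positive value, within real $L^2$ potentials, while the others and the spectrum stay fixed.

Off the Dirichlet spectra, restriction to the vertices identifies solutions on the metric graph with solutions of $M(E)u=0$, where
$$(M(E)u)(x)=\sum_{y\sim x}\frac{u(y)}{s_{xy}(E)}+m_x(E)u(x),\qquad m_x=-\alpha_x-\sum_{y\sim x}\frac{c_{xy}}{s_{xy}}.$$
For the background, $s_0M_0=H_0-\lambda(E)$. Here $\lambda(E)=Dc_0(E)+\alpha_0s_0(E)$, and $D$ is the vertex degree. Precisely, $E$ is *admissible* if $\lambda(E)$ is regular and $E$ is not a Dirichlet eigenvalue of $q_0$ or of any edge.

For admissible $E$, the operator $s_0M(E)=P_0+V(E)$ is of the kind treated in Theorem 2. By the free resolvent formula of [3, §3], a scattering solution $\psi$ on the metric graph restricts to a lattice scattering solution. Depending on the band, $R_0$ may be replaced here by its complex conjugate. This is harmless, since the two resulting amplitudes determine each other by conjugation.

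Extend a plane wave $e'$ to the edges as a background solution. Integration by parts on each edge expresses the quantum graph amplitude as
$$\int(q-q_0)e'\psi+\sum_x(\alpha_x-\alpha_0)e'(x)\psi(x)=-s_0(E)^{-1}\langle e',V(E)\psi\rangle.$$
So two scattering matrices agree at $E$ exactly when the two lattice amplitudes do.

### 8.2 Equivalence of (a), (b) and (c)

Assume (a). Theorem 2 gives $M(E)=g(E)\tilde M(E)g(E)$ on an interval. That is,
$$g_xg_y=\tilde s_{xy}/s_{xy},\qquad m_x=g_x^2\,\tilde m_x.\tag{17}$$
Along a self-avoiding infinite path $x=x_0,x_1,\dots$ we obtain
$$g_x(E)=\prod_{l\ge0}\left(\frac{\tilde s_{x_lx_{l+1}}(E)}{s_{x_lx_{l+1}}(E)}\right)^{(-1)^l}.$$
Let $\mathcal Z$ be the union of all the Dirichlet spectra involved, including that of $q_0$. It is a closed countable subset of $\mathbb R$. By (1), the product defines a zero-free holomorphic function on $\mathbb C\setminus\mathcal Z$, real on $\mathbb R\setminus\mathcal Z$. The identities (17) continue to this connected domain.

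Therefore $m_x/\tilde m_x$ is positive on $\mathbb R\setminus\mathcal Z$. On the upper half-plane, the function $\arg m_x-\arg\tilde m_x$ is harmonic with values in $(-\pi,\pi)$. Its boundary values vanish off $\mathcal Z$, so it vanishes identically. Hence $m_x/\tilde m_x$ is constant, and the constant is $1$ by Fact 2.

Now (17) gives $\tilde s_{xy}^2=s_{xy}^2$, so the Dirichlet spectra agree. The residues and asymptotics of $m_x=\tilde m_x$ give the rest of (c).

Conversely, (c) gives $s_{xy}=\tilde s_{xy}$. The Herglotz functions $m_x$ and $\tilde m_x$ have the same spectral measure, so they differ by an affine function. By Fact 2 this function is zero. Hence $M=\tilde M$, which gives (b). Clearly (b) implies (a).

### 8.3 The uniqueness criterion

Assume (2), and let $(\tilde q,\tilde\alpha)$ satisfy (c). Fix $\mu$ and a connected component of the subgraph formed by the edges with Dirichlet eigenvalue $\mu$. By (2), there is a positive function $\pi$ on its vertices such that
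$$w_{xy}:=\pi(x)\rho_{xy}(\mu)=\pi(y)\rho_{yx}(\mu).$$
By Fact 3, $\tilde\rho_{xy}(\mu)=\rho_{xy}(\mu)e^{\tau_{xy}}$ with $\tau_{yx}=-\tau_{xy}$. Condition (c) reads
$$\sum_yw_{xy}(e^{\tau_{xy}}-1)=0\quad\text{for each }x.$$
Summing over $x$ gives
$$\sum_{\text{edges }xy}w_{xy}(\cosh\tau_{xy}-1)=0.\tag{18}$$

To justify the summation, suppose the component is infinite. Then $\mu$ is an eigenvalue of $q_0$. By (1) and the symmetry of $q_0$, the numbers $\rho_{xy}$, $\rho_{yx}$ and $\tilde\rho_{xy}$ on this component converge exponentially to one positive limit. So $\tau_{xy}$ and $\log(\rho_{xy}/\rho_{yx})$ are absolutely summable. In particular $\pi$ is bounded, and the double sum converges absolutely.

By (18), $\tau=0$. This holds for every $\mu$ and every component, so $\tilde q=q$ by Fact 4.

Finally, suppose (2) fails for some $\mu$ and some cycle, which we may take to be simple. All its edges then have eigenvalue $\mu$. Put $A_l=\rho_{x_lx_{l+1}}(\mu)$ and $B_l=\rho_{x_{l+1}x_l}(\mu)$. Orient the cycle so that $\prod A_l<\prod B_l$, and consider the recursion
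$$t_l=\frac{A_l}{B_{l-1}}\,(t_{l-1}+1).$$
Its return map around the cycle is affine, with slope in $(0,1)$ and positive constant term. So the recursion has a positive periodic solution.

Using Fact 4, change the potential on each edge of the cycle so that $A_l$ becomes $A_l(1+1/t_l)$. By Fact 3, $B_l$ becomes $B_lt_l/(t_l+1)$. The sum in (c) at the vertex $x_l$ changes by
$$\frac{A_l}{t_l}-\frac{B_{l-1}}{t_{l-1}+1}=0.$$
We have obtained $\tilde q\ne q$, equal to $q$ off the cycle, with the same scattering matrix at all admissible energies. ∎
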